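# Anomalous dissipation in a rough Gaussian flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a passive scalar advected by an incompressible Gaussian velocity field with a power-law spectrum on the torus of dimension $d\ge3$. The field may be frozen or correlated in time. For every Hölder exponent $\alpha<1/2$, including the Kolmogorov value $1/3$, we prove that the dissipation of scalar energy does not vanish with the diffusivity. This holds almost surely, simultaneously for all non-constant $H^1$ data. We also show that two particles released at one point separate as $t^{1/(1-2\alpha)}$, and we find the limit law of their transverse distance. The main step is a power-law error bound in a diffusion approximation for the pair, which can be summed over all time scales.

## 1 Introduction

A scalar stirred by a turbulent flow is expected to lose its energy at a rate that stays positive as the molecular diffusivity tends to zero. In Lagrangian terms, two particles that start together should separate in finite time, however weak the molecular noise [3, 8]. This picture has been confirmed for Kraichnan's model, a rough Gaussian velocity that is white in time [3, 15, 17]. It has also been confirmed for specially constructed flows [1, 4, 6, 7], some of them autonomous [11].

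It is natural to ask what happens when Kraichnan's field is frozen, or is given a positive correlation time. With the Kolmogorov spectrum this is the simplest model of synthetic turbulence. The answer is not automatic. Anomalous dissipation fails for certain time-correlated variants of Kraichnan's model [17]. It also fails for wide classes of random autonomous flows in the plane, and for random flows with a special geometric structure in higher dimensions [2]. The physics literature predicts that the sweeping of small eddies by large ones changes the law of pair separation [5, 9, 18]. In particular, Thomson and Devenish [18] argued that under strong sweeping Richardson's $t^3$ law for the squared distance is replaced by $t^6$.

We prove that anomalous dissipation occurs in these Gaussian models for all $d\ge3$ and $\alpha<1/2$, and we establish the $t^6$ law in distribution. To the best of our knowledge, neither statement has been proved before. The sweeping heuristic, and the role it gives to the exponent $1/2$, come from the works just cited.

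The method comes from the paper of Komorowski and Ryzhik [14] on weakly random Hamiltonian flows. Kesten and Papanicolaou [12, 13] had shown that a particle moving through new territory in a weak random field is asymptotically a diffusion. Komorowski and Ryzhik proved the corresponding martingale identity, up to a stopping time, with an error that is a power of the coupling constant. This allowed them to leave the kinetic time scale. Our problem has no small coupling constant. However, a pair at distance $r$ is carried at a speed of order one through eddies of amplitude $r^\alpha$, so each small scale is a weak coupling problem. Power-law errors can then be added over all scales above the molecular one, whose number diverges as the diffusivity vanishes.

Section 2 describes the model and states the results. Section 3 contains the error estimate. The separation law is derived in Section 4, and anomalous dissipation in Section 5. Appendix A contains the proof of Lemma 3.6.

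## 2 The main result and preliminaries

### 2.1 The notation

We fix $d\ge3$ and $\alpha\in(0,1/2)$, and set
$$p=1-2\alpha,\qquad \xi=1+2\alpha=2-p,\qquad \nu=(d-1)/p .$$
Functions on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ are identified with periodic functions. The letter $\rho$ denotes a dyadic number, called a scale. Constants $c,C>0$ may change from line to line. They never depend on the diffusivity $\kappa$ or on the small time $t$.

### 2.2 The random medium

Let $u$ be the centered, divergence-free Gaussian field with covariance
$$\mathbb E\,u(s,x)\otimes u(0,0)=\Theta(s)\sum_{k\in2\pi\mathbb Z^d\setminus0}S(k)e^{ik\cdot x},\qquad S(k)=|k|^{-d-2\alpha}\Big(I-\frac{k\otimes k}{|k|^2}\Big).$$
Here $\Theta$ is a real covariance function with $|1-\Theta(s)|\le C|s|$. The frozen field corresponds to $\Theta\equiv1$, and the Ornstein–Uhlenbeck field to $\Theta(s)=e^{-|s|}$. The Kolmogorov spectrum is $\alpha=1/3$.

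We use a standard finite range decomposition. Choose a radial $\varphi\in C_c^\infty(\{|x|<1/4\})$ with $\int_0^\infty\lambda^{d+1+2\alpha}|\hat\varphi(\lambda e)|^2d\lambda=1$ for unit vectors $e$. Put
$$S_\rho(k)=(|k|^2I-k\otimes k)\int_{\rho/2}^{\rho}\lambda^{d+1+2\alpha}|\hat\varphi(\lambda k)|^2d\lambda,\qquad C_\rho(x)=\int S_\rho(k)e^{ik\cdot x}\frac{dk}{(2\pi)^d}.$$
Then $S=\sum_\rho S_\rho$ and $C_\rho(x)=\rho^{2\alpha}C_1(x/\rho)$. The matrix $C_\rho$ is smooth, even, symmetric and divergence free, and it vanishes for $|x|\ge\rho/2$.

We may therefore write $u=\sum_{\rho\le1}u_\rho$ with independent Gaussian terms. For $\rho\le1/2$ the covariance of $u_\rho$ is $\Theta$ times the periodization of $C_\rho$. The term $u_1$ collects the remaining scales and is smooth in $x$.

### 2.3 The main results

Let $\theta^\kappa$ solve
$$\partial_t\theta^\kappa+u\cdot\nabla\theta^\kappa=\kappa\Delta\theta^\kappa,\qquad\theta^\kappa(0)=\theta_0 .$$
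The energy dissipated by time $T$ is
$$\mathcal E_\kappa(T,\theta_0)=2\kappa\int_0^T\|\nabla\theta^\kappa\|_{L^2}^2dt=\|\theta_0\|_{L^2}^2-\|\theta^\kappa(T)\|_{L^2}^2 .$$

**Theorem 2.1.**

(i) *Let $\kappa_n\to0$ be any sequence of positive numbers. Almost surely, for all non-constant $\theta_0\in H^1(\mathbb T^d)$ and all $T>0$,*
$$\limsup_{n\to\infty}\mathcal E_{\kappa_n}(T,\theta_0)>0 .$$

(ii) *For each such $\theta_0$ and $T$, we have $\lim_{\varepsilon\to0}\liminf_{\kappa\to0}\mathbb P[\mathcal E_\kappa(T,\theta_0)\ge\varepsilon]=1$.*

(iii) *For each $T>0$ there is $c>0$ such that all mean-zero $\theta_0\in L^2(\mathbb T^d)$ satisfy*
$$\liminf_{\kappa\to0}\mathbb E\,\mathcal E_\kappa(T,\theta_0)\ge c\|\theta_0\|_{L^2}^2 .$$

Now let $B,B'$ be Brownian motions, independent of each other and of $u$, and let
$$dX_s=u(s,X_s)ds+\sqrt{2\kappa}\,dB_s,\qquad dX'_s=u(s,X'_s)ds+\sqrt{2\kappa}\,dB'_s,\qquad X_0=X_0'=0 .\tag{2.1}$$
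An equation with bounded measurable drift and nondegenerate additive noise has a pathwise unique strong solution [19]. We set $D_s=X_s-X'_s$ and $U=u(0,0)$. We write $y$ for the projection of a vector $D$ onto $U^\perp$.

Define the diffusion matrix
$$\mathcal A=\sum_\rho\mathcal A_\rho,\qquad \mathcal A_\rho(D,U)=\int_{\mathbb R}\big[C_\rho(\sigma U)-C_\rho(\sigma U+D)\big]d\sigma ,$$
where the sum is over all dyadic $\rho$. Let $\mathcal Lf=\mathcal A:\nabla_D^2f$. Scaling and the evenness of $C_\rho$ give
$$|\mathcal A_\rho|\le C|U|^{-1}\rho^\xi\min(1,|y|^2/\rho^2).\tag{2.2}$$
In Fourier variables,
$$\mathcal A=\frac{(2\pi)^{1-d}}{|U|}\int_{U^\perp}(1-\cos k\cdot y)\,S(k)\,dk .$$
This matrix is homogeneous of degree $\xi$ in $y$. Since $U^\perp$ has dimension at least two, it satisfies
$$c|U|^{-1}|y|^\xi I\le\mathcal A\le C|U|^{-1}|y|^\xi I .\tag{2.3}$$
Its block on $U^\perp$ is isotropic and divergence free in $y$. Hence
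$$\mathcal LF(|y|)=\frac b{|U|}|y|^\xi\Big(F''+\frac{d-2+\xi}{|y|}F'\Big),\tag{2.4}$$
where $b=(2\pi)^{1-d}\int_{\mathbb R^{d-1}}(1-\cos k_1)(1-k_1^2/|k|^2)|k|^{-d-2\alpha}dk>0$.

**Theorem 2.2.** *Let $t\to0$, with $\kappa=\kappa(t)$ chosen arbitrarily in $(0,t^{4/p}]$. Then $t^{-1/p}D_t$ is tight. Moreover,*
$$\Big(U,\ \frac{|U|\,|y_t|^p}{bp^2\,t}\Big)$$
*converges in law to $(U,\Gamma_\nu)$, where $\Gamma_\nu$ is independent of $U$ and has density $z^{\nu-1}e^{-z}/\Gamma(\nu)$.*

For $\alpha=1/3$ this says that $|D_t|^2$ is typically of order $t^6$, however small $\kappa$ is.

**Corollary 2.3.** *Almost surely, the problem $\dot x=u(s,x)$, $x(0)=x_0$, has more than one solution for almost every $x_0$.*

**Remark 2.4.** We do not prove that $\theta^\kappa$ converges as $\kappa\to0$. This is why (i) contains an upper limit. We make no claim for $\alpha\ge1/2$.

### 2.4 A formal derivation of the relative diffusion

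For short times both particles move with a velocity close to $U$. At distance $r$, their relative velocity has size $r^\alpha$ and is renewed after a time $r/|U|$. The Kubo formula then suggests the generator $\mathcal L$, with diffusivity of order $r^\xi/|U|$. On functions of $y$ this is the two-particle generator of Kraichnan's model in dimension $d-1$, with exponent $\xi<2$. The distance $r$ should thus double in a time $r^p$, and these times are summable over dyadic $r$.

This does not yet prove separation, because $D\equiv0$ also solves the martingale problem for $\mathcal L$. To exclude it, we have to follow the pair all the way from the molecular scale.

## 3 From the flow to the relative diffusion: the error estimate

### 3.1 Outline of the proof

During a time $t$ the relevant separation is $r=t^{1/p}$. We treat each scale $\rho$ by going back a time slightly longer than $\rho$ and extrapolating the trajectory. The extrapolated point lies in unexplored territory, where $u_\rho$ is conditionally centered. Scales far from $r$ then give small errors, while scales close to $r$ produce $\mathcal L$. The scales that are too small for sweeping to dominate molecular diffusion are handled separately.

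### 3.2 The stopping time and the cut-offs

Fix $\delta\in(0,1)$ and let $\mathcal U=\{\delta\le|U|\le1/\delta\}$. Constants may depend on $\delta$. With a small $\gamma>0$ to be chosen, set
$$r=t^{1/p},\qquad\Lambda=r^{-\gamma},\qquad R=\Lambda r,\qquad\tau=\inf\{s:|D_s|\ge R\}.$$
Let $\mathcal G_t=\sigma(u_\rho:\rho>t)$. A *weight* is a variable $G$ with $0\le G\le1_{\mathcal U}$ that is measurable with respect to $U$ and $\mathcal G_t$. A *test function with constant $A$* is a function $f(s,D,U)$, of class $C^1$ in $s$ and $C^3$ in $D$, such that
$$|f|+\sum_{j=1}^3(r/\Lambda)^j|\nabla^jf|+rt\Lambda^{-2}|\partial_s\nabla f|\le A .$$

**Proposition 3.1.** *There are $\gamma,c_0>0$, independent of $\delta$, with the following property. Let $t$ be small, $0<\kappa\le r^\xi$ and $0\le t_1\le t_2\le t$. Then for every weight $G$ and every test function $f$ on $[t_1,t_2]$ with constant $A$,*
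$$\Big|\mathbb E\,G1_{\tau>t_1}\Big[f(t_2\wedge\tau,D_{t_2\wedge\tau})-f(t_1,D_{t_1})-\int_{t_1}^{t_2\wedge\tau}(\partial_s+\mathcal L+2\kappa\Delta)f(s,D_s)ds\Big]\Big|\le CAr^{c_0}.$$

We write $a\preceq a'$ if $a\le C\Lambda^{C'}a'$ with $C'$ independent of $\gamma$. In particular $\log(1/r)\preceq1$. We abbreviate $u(s,X_s)$ to $u(X_s)$, and do the same for the other fields.

Let $\Omega_t$ be the event that $\mathcal U$ occurs and that, for all $s,\sigma\in[0,t]$ and all $x,x'$,
$$\|\nabla^ju_\rho(s)\|_\infty\le\Lambda\rho^{\alpha-j}\quad(\rho\ge r^3,\ j\le2),\qquad\sum_{\rho<r^3}\|u_\rho(s)\|_\infty\le\Lambda r^{3\alpha},$$
$$|u(s,x)-u(\sigma,x')|\le\Lambda(|x-x'|+|s-\sigma|+r^3)^\alpha,$$
$$|B_s-B_\sigma|+|B_s'-B_\sigma'|\le\Lambda(|s-\sigma|+r^3)^{1/2}.$$
Each of these Gaussian suprema, divided by its natural size, has mean $O(\sqrt{\log(1/r)})$ and Gaussian tails. Thus $\mathbb P[\mathcal U\setminus\Omega_t]=O(r^N)$ for every $N$.

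On $\Omega_t$ both particles stay within $C\Lambda t$ of the origin. Therefore
$$|u(X_s)-U|+|u(X'_s)-U|\preceq t^\alpha.\tag{3.1}$$
Let $\rho_*=\max(r^3,\Lambda^2\kappa)$, so that $\rho_*\preceq r^\xi$. Over times longer than $\Lambda\rho_*$ the Brownian displacement is negligible compared with the drift. On $\Omega_t$ we thus have
$$\tfrac\delta4(s-\sigma)\le|X_s-X_\sigma|\le C(s-\sigma)\qquad\text{if }s-\sigma\ge\Lambda\rho_*,\tag{3.2}$$
and the same bounds for $X'$. We also have
$$|D_s-D_\sigma|\preceq r^{1+\alpha}\qquad\text{if }s\le\tau\text{ and }0\le s-\sigma\le\Lambda^2r.\tag{3.3}$$

### 3.3 A consequence of the finite range of dependence

Let $v$ be a finite sum of fields $u_{\rho'}$ with $\rho'\le\rho\le t$, and let $C_v$ be its spatial covariance. Let $\mathcal H$ be generated by $B$, $B'$ and all the other fields $u_{\rho'}$.

Fix $s_1,s_2\in[0,t]$. Let $K$ be a random compact set that contains $X[0,s_1]\cup X'[0,s_2]$ and is determined by $\mathcal H$, these two pieces of path, and the values of $v$ on them. Let $\hat K$ be the union of the closed grid cubes of side $\rho$ that meet the closed $\rho$-neighborhood of $K$. Let $\mathcal F(K)$ be generated by $\mathcal H$, the two pieces of path, $\hat K$, and the restriction of $v$ to $[0,t]\times\hat K$. Every weight is $\mathcal F(K)$-measurable.

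**Lemma 3.2.** *Given $\mathcal F(K)$, the field $v$ has its unconditional law on $\{x:\operatorname{dist}(x,\hat K)\ge\rho\}$. If $x,x'$ are $\mathcal F(K)$-measurable and $x$ lies in this set, then for any spatial derivative $\partial$ of order at most one,*
$$\mathbb E[\partial v(s,x)\otimes v(\sigma,x')\,|\,\mathcal F(K)]=\Theta(s-\sigma)\,\partial C_v(x-x').$$

*Proof.* Fix a union of cubes $K_0$. Replace $v$ in (2.1) by $\chi v$, where $\chi$ is supported in $K_0$ and equals one at distance at least $\rho/2$ from its complement. By pathwise uniqueness, the modified and original paths agree until they leave $\{\chi=1\}$. Hence the event $\{\hat K=K_0\}$, and the pieces of path on this event, are functions of $\mathcal H$ and $v|_{K_0}$.

Conditioning on $\mathcal F(K)$ therefore reduces to conditioning on $v|_{K_0}$ for a deterministic $K_0$. The first claim follows from the finite range of $C_v$. For the second, split $v(\sigma,x')$ into its conditional mean and an independent remainder. The conditional mean is uncorrelated with $\partial v(s,x)$, so the remainder carries the whole covariance. $\Box$

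### 3.4 The contribution of a single scale

Let $\rho_*\le\rho\le t/\Lambda^2$ and $h=\Lambda\rho$. For $h\le s\le t$ define
$$Y(s)=X_{s-h}+h\,u(X_{s-h})+\sqrt{2\kappa}\,(B_s-B_{s-h}).$$
On $\Omega_t$,
$$|X_s-Y(s)|\preceq\rho^{1+\alpha}.\tag{3.4}$$

We apply Lemma 3.2 with $v=u_\rho$ and two choices of an increasing family $K_s$.

* Let $K_s$ consist of $X[0,s]$ and the points $Y(\sigma)$, $\sigma\le s$. Put $\zeta_\rho(s)=u_\rho(s,Y(s))$.
* If $\rho\ge R$, let $K_s$ also contain $X'[0,s]$ and the points $Y(\sigma)-D_{\sigma-h}$, $\sigma\le s$. Put
$$\bar\zeta_\rho(s)=1_{\tau>s-h}\big[u_\rho(s,Y(s))-u_\rho(s,Y(s)-D_{s-h})\big].$$

In both cases we replace the variable by zero if $s<h$, or if one of its evaluation points is within $\rho$ of $\hat K_{s-h}$. By (3.2) and (3.4), the second replacement changes nothing on $\Omega_t$. Each variable is $\mathcal F(K_s)$-measurable and is centered given $\mathcal F(K_{s-h})$.

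For an interval $I\subset[0,t]$ write $\|g\|_I=\sup_{I'\subset I}|\int_{I'}g\,ds|$, where the supremum is over subintervals.

**Lemma 3.3.** *On $\Omega_t$, for $s\ge h$,*
$$|u_\rho(X_s)-\zeta_\rho(s)|\preceq\rho^{2\alpha}.\tag{3.5}$$
*If also $\rho\ge R$ and $s<\tau$, then*
$$|u_\rho(X_s)-u_\rho(X'_s)-\bar\zeta_\rho(s)|\preceq\rho^{-p}r+\rho^{\alpha-1}|D_s-D_{s-h}|.\tag{3.6}$$
*For an interval $I$ of length $H$,*
$$\mathbb E\|\zeta_\rho\|_I\preceq\sqrt H\,\rho^{\xi/2},\qquad\mathbb E\|\bar\zeta_\rho\|_I\preceq\sqrt H\,\rho^{-p/2}r.\tag{3.7}$$

*Proof.* The bound (3.5) follows from (3.4). The function $u_\rho(x)-u_\rho(x-D)$ has derivatives at most $\Lambda\rho^{\alpha-2}|D|$ in $x$ and $\Lambda\rho^{\alpha-1}$ in $D$. Together with (3.4), this gives (3.6).

For fixed $\sigma\in[0,h)$, the variables $\zeta_\rho(\sigma+jh)$ are martingale differences with $L^2$ norm at most $C\rho^\alpha$. Doob's inequality and integration in $\sigma$ give $\mathbb E\|\zeta_\rho\|_I\le C\sqrt{Hh}\,\rho^\alpha$ when $H\ge h$. For $H<h$ this bound is immediate. The argument for $\bar\zeta_\rho$ is the same, with $\rho^{\alpha-1}R$ in place of $\rho^\alpha$. $\Box$

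The smallest scales form the field $w=\sum_{\rho<\rho_*}u_\rho$. On $\Omega_t$ it satisfies $\|w\|_\infty\preceq r^{\xi\alpha}$.

**Lemma 3.4.** *For an interval $I$ of length $H$,*
$$\mathbb E\,1_{\Omega_t}\|w(X_\cdot)\|_I\preceq\sqrt H\,r^{\xi^2/2}+Hr^{3\alpha}.$$

*Proof.* If $\rho_*=r^3$, this follows from the definition of $\Omega_t$. Otherwise we use the forward–backward martingale argument of Lyons and Zheng [16].

By homogeneity we may start $X$ from the uniform distribution. Given $u$, this distribution is preserved, and the time-reversed process is a diffusion with the opposite drift. Add Itô's formulas for a smooth $\psi(s,X_s)$ in the two time directions. All first-order terms cancel. Hence $2\kappa\int\Delta\psi\,ds$ is the sum of a forward and a backward martingale increment, each with variance $2\kappa\int\|\nabla\psi\|_{L^2}^2ds$.

Approximating $\psi=\Delta^{-1}w$ by smooth functions and applying Doob's inequality, we get
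$$\mathbb E\|w(X_\cdot)\|_I^2\le C\kappa^{-1}H\,\mathbb E\|w(0)\|_{\dot H^{-1}}^2\le C\kappa^{-1}H\rho_*^{2+2\alpha}\preceq H\kappa^\xi\le Hr^{\xi^2}.$$
The second inequality uses $|k|^{-2}|S_\rho(k)|\le C\rho^{d+2+2\alpha}(1+\rho|k|)^{-d-1}$. $\Box$

Lemma 3.4 and the statements about $\zeta_\rho$ hold equally for $X'$.

### 3.5 An estimate of the increments

**Lemma 3.5.** *For $R\le H\le t$,*
$$m(H):=\sup_{0\le s\le t-H}\mathbb E\,1_{\Omega_t}|D_{(s+H)\wedge\tau}-D_{s\wedge\tau}|\preceq\sqrt H\,r^{\xi/2}.$$

*Proof.* Let $M=\sup_Hm(H)/\sqrt H$, which is finite. Let $\rho_1=\Lambda^{C_1}r$, with $C_1\ge1$ chosen below. We shall use $Hr^{2\alpha}\le\sqrt H\,r^{\xi/2}$, which holds because $H\le r^p$.

The Brownian term and the field $w$ contribute $\preceq\sqrt H\,r^{\xi/2}$ to $m(H)$. So do the scales $\rho_*\le\rho\le\rho_1$. This follows from (3.5) and (3.7), applied to each particle, with the supremum bound on $u_\rho$ for times before $h$. The scales $\rho>t/\Lambda^2$ contribute $\preceq Ht^{\alpha-1}r\le\sqrt H\,r^{\xi/2}$.

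For $\rho_1<\rho\le t/\Lambda^2$ we use (3.6) and (3.7). The times in $[0,h]$ and $[\tau,\tau+h]$ give an error $\preceq\min(H,h)\rho^{\alpha-1}r$. The contribution of such a scale is therefore
$$\preceq\sqrt H\,\rho^{-p/2}r+H\rho^{-p}r+H\rho^{\alpha-1}m(h)\ \preceq\ \sqrt H\,\big(r^{\xi/2}+(r/\rho)^{p/2}M\big).$$
After summation over $\rho$, the coefficient of $\sqrt H\,M$ is at most $C\Lambda^{C_0-C_1p/2}$, where $C_0$ does not depend on $C_1$. Choose $C_1>2C_0/p$. This coefficient is then below $1/2$, and $M\preceq r^{\xi/2}$. $\Box$

### 3.6 Proof of Proposition 3.1

We may take $A=1$. For a field $v$ put
$$\mathcal I(v)=\mathbb E\,G1_{\tau>t_1}\int_{t_1}^{t_2\wedge\tau}\nabla f(s,D_s)\cdot\big(v(X_s)-v(X'_s)\big)ds .$$
Let $\mathcal J$ be the same expression with the integrand $\mathcal Lf(s,D_s)$. The stochastic integral in Itô's formula is centered given $u$, so we need to bound $\mathcal I(u)-\mathcal J$. The scales near $r$ are covered by the next lemma, proved in Appendix A.

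**Lemma 3.6.** *There is $\beta\in(0,\alpha/2)$ such that, for $\gamma\le\beta$, the sum $v$ of the fields $u_\rho$ with $r^{1+\beta}\le\rho\le r^{1-\beta}$ satisfies $|\mathcal I(v)-\mathcal J|\preceq r^{p\beta}$.*

It remains to show that the other scales are negligible. All variables below have second moments bounded by a fixed negative power of $r$. The complement of $\Omega_t$ can thus be removed or restored at a cost $O(r^N)$. Since $t=r^p$, an error $r^{-p+c}$ in the integrand contributes $r^c$.

*The scales $\rho>t/\Lambda^2$.* Their sum has Lipschitz constant $\preceq t^{\alpha-1}$. They contribute $\preceq t\,r^{-1}t^{\alpha-1}r=t^\alpha$.

*The scales $r^{1-\beta}<\rho\le t/\Lambda^2$.* Replace the integrand, including the indicator of $s<\tau$, by $\nabla f(s,D_{s-h})\cdot\bar\zeta_\rho(s)$. The product of this with $G$ has mean zero. The times in $[0,h]$ and $[\tau,\tau+h]$ cost $\preceq h\rho^{\alpha-1}\preceq t^\alpha$. At other times, (3.6) and Lemma 3.5 bound the mean error by
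$$\preceq\rho^{-p}+r^{-1}\rho^{\alpha-1}m(h)\preceq r^{-p}(r/\rho)^{p/2}.$$
These scales contribute $\preceq t^\alpha+r^{p\beta/2}$.

*The scales $\rho_*\le\rho<r^{1+\beta}$.* We treat the term with $X$; the other is symmetric. Let $H_0=\Lambda^2r$. Replace $1_{\tau>s}\nabla f(s,D_s)$ by $1_{\tau>s-H_0}\nabla f(s,D_{s-H_0})$. The times in $[0,H_0]$ and $[\tau,\tau+H_0]$ cost $\preceq r^\alpha$. At other times the error is $\preceq r^{\alpha-1}\rho^\alpha$, by (3.3). Next replace $u_\rho(X_s)$ by $u_\rho(s,Y(s))$, with an error $\preceq r^{-1}\rho^{2\alpha}$.

Apply Lemma 3.2 with $K=X[0,s-h]\cup X'[0,s-H_0]$. On $\Omega_t\cap\{\tau>s-H_0\}$ the second piece lies within $R$ of $X[0,s-H_0]$, and $R=H_0/\Lambda$. By (3.2), the point $Y(s)$ is then at distance at least $\rho$ from $\hat K$. The remaining term therefore has mean $O(r^N)$. These scales contribute $\preceq r^{\alpha\beta}$.

*The field $w$.* Divide $[t_1,t_2]$ into at most $t/H_0+1$ intervals of length at most $H_0$, and freeze $\nabla f$ at the beginning of each. By (3.3), the error in the integrand is
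$$\preceq(r^{\alpha-1}+t^{-1})\,r^{\xi\alpha}\preceq r^{-p+2\alpha^2}.$$
By Lemma 3.4, the frozen terms contribute
$$\preceq(t/H_0)\,r^{-1}\big(\sqrt{H_0}\,r^{\xi^2/2}+H_0r^{3\alpha}\big)\preceq r^{2\alpha^2}.$$

Altogether $|\mathcal I(u)-\mathcal J|\preceq r^{2c_0}$, with $c_0>0$ independent of $\gamma$. We now fix $\gamma$ so small that the accumulated power of $\Lambda$ is at most $r^{-c_0}$. $\Box$

### 3.7 An estimate of the stopping time

Fix a smooth $\psi:\mathbb R^d\to[0,1]$ with $\psi=0$ on $|D|\le1/2$ and $\psi=1$ on $|D|\ge1$. For $f=\psi(D/R)$, (2.3) gives $|(\mathcal L+2\kappa\Delta)f|\le CR^{-p}=C\Lambda^{-p}/t$ on $\mathcal U$. Proposition 3.1 then yields
$$\mathbb P[\mathcal U\cap\{\tau\le t\}]\le C(r^{p\gamma}+r^{c_0}).\tag{3.8}$$

## 4 From the relative diffusion to separation: proof of Theorem 2.2

We first exclude the solution that stays at zero. Here the power-law form of the errors is essential. Let $\gamma'=\gamma/4$.

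**Lemma 4.1.** *There are $A_0,C,c>0$ such that, for small $t$ with $t^{(1+\gamma')/p}\ge A_0\kappa^{1/\xi}$,*
$$\mathbb P\big[\mathcal U\cap\{|y_t|\le t^{(1+\gamma')/p}\}\big]\le Ct^c .$$

*Proof.* For $\ell>0$ let $q=|y|/\ell$ and $f=(1+q^2)^{-1/2}$. By (2.4),
$$\mathcal Lf=\frac{b|y|^\xi}{|U|\ell^2(1+q^2)^{3/2}}\Big[\frac{3q^2}{1+q^2}-(d-1+\xi)\Big],$$
$$\Delta f=\frac{1}{\ell^2(1+q^2)^{3/2}}\Big[\frac{3q^2}{1+q^2}-(d-1)\Big].$$
The first bracket is at most $-2\alpha$. The second is at most $-1$ for $q\le1/2$, and at most $1$ everywhere. Hence, if $A_0\ge1$ is large and $\ell\ge A_0\kappa^{1/\xi}$, then on $\mathcal U$
$$(\mathcal L+2\kappa\Delta)f\le-c\,(\kappa+|y|^\xi)\,\ell^{-2}(1+q^2)^{-3/2}.\tag{4.1}$$

Take $\ell(s)=\max(A_0\kappa^{1/\xi},s^{(1+\gamma')/p})$, and let $t_\kappa$ be the time at which the two entries are equal. Put $F(s)=\mathbb E\,1_{\mathcal U}f(s,D_s)$. For every $t'\ge t_\kappa$ we have $\kappa\le t'^{\,\xi/p}$, so Proposition 3.1 applies with time horizon $t'$.

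On $[0,t_\kappa]$ the length $\ell$ is constant, and the right side of (4.1) is at most $-c\ell^{-p}f^{1+p}$. Proposition 3.1 with horizon $t_\kappa$ gives
$$\frac1{t_\kappa}\int_0^{t_\kappa}\mathbb E\,1_{\mathcal U}1_{\tau>s}f(D_s)^{1+p}ds\le\frac{C\ell^p}{t_\kappa}=Ct_\kappa^{\gamma'}.$$
By Hölder's inequality and (3.8), $F(s_0)\le Ct_\kappa^c$ for some $s_0\le t_\kappa$. A second application of the proposition, on $[s_0,t_\kappa]$, gives $F(t_\kappa)\le Ct_\kappa^c$.

For $s\ge t_\kappa$ we have $0\le\partial_sf\le Cs^{-1}q^2(1+q^2)^{-3/2}$. Since $|y|^\xi\ell^{-2}=|y|^{-p}q^2$, the right side of (4.1) dominates this term when $|y|^p\le c's$, for a small $c'$. When $|y|^p>c's$ we have $f\le Cs^{\gamma'/p}$. In both cases
$$(\partial_s+\mathcal L+2\kappa\Delta)f\le Cs^{\gamma'/p-1}.$$
Proposition 3.1 and (3.8), with horizon $t'$, now give
$$F(t')\le F\big(\max(t'/2,t_\kappa)\big)+Ct'^{\,c}.$$
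Summing over $t'=t,t/2,t/4,\dots$ gives $F(t)\le Ct^c$. The lemma follows because $f\ge2^{-1/2}$ for $q\le1$. $\Box$

For the rest of this section $\kappa\le t^{4/p}=r^4$. The notation $o(1)$ refers to $t\to0$, uniformly in such $\kappa$ and in the weight $G$.

**The transverse law.** Let $Z=|U||y|^p/(bp^2)$. By (2.4), $\mathcal L$ acts on functions of $Z$ as $Z\partial_Z^2+\nu\partial_Z$ for $y\ne0$. Fix $\lambda>0$ and $t'\in[t/2,t]$, and set $\mu=\lambda/t'$. The function
$$g(s,Z)=(1+\mu(t'-s))^{-\nu}\exp\Big(-\frac{\mu Z}{1+\mu(t'-s)}\Big)$$
solves $(\partial_s+Z\partial_Z^2+\nu\partial_Z)g=0$.

Let $f$ be obtained from $g$ by replacing $|y|^p$ with $(|y|^2+\ell^2)^{p/2}$, where $\ell=r^{1+\gamma/2}$. On $\mathcal U$ this is a test function with a constant depending only on $\lambda$ and $\delta$. Direct differentiation gives
$$|(\partial_s+\mathcal L)f|\le\frac Ct\min\Big(1,\frac{\ell^2}{|y|^2}\Big),\qquad t\kappa|\Delta f|=o(1).$$
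Fix $\eta>0$. For each $s\in[\eta t,t]$, Lemma 4.1 shows that on $\mathcal U$ we have $|y_s|\ge cr^{1+\gamma/4}\gg\ell$, except with probability $o(1)$. We apply Proposition 3.1 on $[0,t']$, use (3.8) and $\ell^p=o(t)$, and let $\eta\to0$. This gives
$$\mathbb E\,Ge^{-\lambda Z_{t'}/t'}=(1+\lambda)^{-\nu}\,\mathbb EG+o(1),\qquad t/2\le t'\le t.\tag{4.2}$$
Since $G$ may be any function of $U$ between $0$ and $1_{\mathcal U}$, and $\delta$ is arbitrary, this proves the convergence in Theorem 2.2.

**The tails.** Let $\pi(A)=\sup_{s\le t}\mathbb E\,G1\{|D_s|\ge Ar\}$ for $A\ge1$. For $f=\psi(D/(2Ar))$, the function $(\mathcal L+2\kappa\Delta)f$ is supported in $|D|\ge Ar$ and is bounded on $\mathcal U$ by $CA^{-p}/t$. Hence $\pi(2A)\le CA^{-p}\pi(A)+o(1)$. Iterating, we find for each fixed $A$ that
$$\pi(A)\le CA^{-2}\,\mathbb EG+o(1),\tag{4.3}$$
with $C$ independent of $A$. This proves tightness and completes the proof of Theorem 2.2. $\Box$

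We shall also need separation in every direction.

**Lemma 4.2.** *There is $c_\delta\in(0,1)$ such that, uniformly in unit vectors $e$,*
$$\mathbb E\,G\,1\{|e\cdot D_t|\ge c_\delta r,\ |D_t|\le r/c_\delta\}\ge c_\delta\,\mathbb EG-o(1).$$

*Proof.* Take $\lambda=1$ in (4.2). Since $\nu>1$, we obtain $\mathbb E\,G1\{Z_s\ge s/4\}\ge\frac14\mathbb EG-o(1)$ for $s\in[t/2,t]$. Let
$$f=(e\cdot D/r)^2\big(1-\psi(D/(2Ar))\big).$$
By (2.3), on $\mathcal U$,
$$t(\mathcal L+2\kappa\Delta)f\ge c\,1\{s\ge t/2,\ Z\ge s/4\}-CA^\xi1\{|D|\ge Ar\}.$$
Proposition 3.1, (3.8) and (4.3) give
$$\mathbb E\,Gf(D_t)\ge(c/8-CA^{\xi-2})\,\mathbb EG-o(1).$$
Fix $A$ so that the bracket is at least $c/16$. To conclude, use $f\le\varepsilon^2+4A^2\,1\{|e\cdot D|\ge\varepsilon r,\ |D|\le2Ar\}$ with a small $\varepsilon$. $\Box$

**Proof of Corollary 2.3.** Given $\varepsilon>0$, Theorem 2.2 provides $t,\eta>0$ such that $\mathbb P[|D_t|\ge\eta]\ge1-\varepsilon$ for all small $\kappa$. The laws of $(u,X,X')$ are tight as $\kappa\to0$. Under any limit law, both paths are integral curves of $u$ starting at the origin, and they differ with probability at least $1-\varepsilon$. Uniqueness from the origin thus fails almost surely. Homogeneity and Fubini's theorem finish the proof. $\Box$

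## 5 The dissipation of scalar energy: proof of Theorem 2.1

Fix $t$, and let $X^x,X'^x$ solve (2.1) from the point $x$ with the drift $-u(t-s,\cdot)$. This drift has the same law as $u$, so Section 4 applies to it. Write $P^u,E^u$ for probability and expectation over the Brownian motions.

We have $\theta^\kappa(t,x)=E^u\theta_0(X^x_t)$, and the diffusion preserves Lebesgue measure. This gives the fluctuation–dissipation identity [8]
$$\mathcal E_\kappa(t,\theta_0)=\frac12\int_{\mathbb T^d}E^u\big|\theta_0(X_t^x)-\theta_0(X'^x_t)\big|^2dx.\tag{5.1}$$
The left side is nondecreasing in $t$, so small times suffice.

### 5.1 The mean dissipation

By homogeneity and Parseval's identity, (5.1) gives
$$\mathbb E\,\mathcal E_\kappa(t,\theta_0)=\sum_k|\hat\theta_0(k)|^2m_k(t),\qquad m_k(t)=\mathbb E(1-\cos k\cdot D_t).$$
Taking $\theta_0=\cos k\cdot x$ shows that $m_k$ is nondecreasing.

Use Lemma 4.2 with $\delta=1/2$, $G=1_{\mathcal U}$, $e=k/|k|$ and $r=\min(c_\delta/|k|,r_0)$. Here $r_0\le T^{1/p}$ is a small constant. On the event in that lemma, $|k\cdot D_t|$ lies between a positive constant independent of $k$ and $1$. Therefore $\liminf_{\kappa\to0}m_k(T)\ge c$ for all $k\ne0$. Fatou's lemma gives (iii).

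### 5.2 Almost sure dissipation

Fix $\delta$, a small ball $O$ and a unit vector $e$, and write $c=c_\delta$. Let $A_x$ be the event that both paths from $x$ stay within $\sqrt t$ of $x$ up to time $t$, and that their difference at time $t$ satisfies
$$|e\cdot D_t|\ge cr,\qquad|D_t|\le r/c .$$
Set $Q=\int_OP^u(A_x)dx$, and define the event
$$\mathcal B(t,\kappa)=\big\{4\delta\le|u(0,\cdot)|\le1/(4\delta)\text{ on }O,\ \ Q<c|O|/4\big\}.$$

**Lemma 5.1.** *As $t\to0$, $\ \sup_{\kappa\le t^{4/p}}\mathbb P[\mathcal B(t,\kappa)]\to0$.*

*Proof.* Let $V(x)=\sum_{\rho>t}u_\rho(t,x)$. Then $\|V-u(0,\cdot)\|_\infty\to0$ in probability. Let $q_x=\mathbb P[A_x|\mathcal G_t]$ and
$$N_x=\{q_x<c/2,\ \ 2\delta\le|V(x)|\le1/(2\delta)\}\in\mathcal G_t .$$
The weight $G=1_{N_0}1_{\mathcal U}$ has mean $\mathbb P[N_0]-o(1)$. The paths leave the ball of radius $\sqrt t$ with probability $o(1)$. Hence Lemma 4.2 gives
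$$c\,\mathbb P[N_0]-o(1)\le\mathbb P[N_0\cap A_0]\le\tfrac c2\,\mathbb P[N_0].$$
Thus $\mathbb P[N_x]=\mathbb P[N_0]=o(1)$. On the event that $u(0,\cdot)$ satisfies the bounds in the definition of $\mathcal B$, it follows that $\int_Oq_xdx\ge c|O|/3$, except with probability $o(1)$.

By pathwise uniqueness, $P^u(A_x)$ depends only on the field within $2\sqrt t$ of $x$. The scales $\rho\le t$ have range at most $t$. Given $\mathcal G_t$, the variables $P^u(A_x)$ and $P^u(A_{x'})$ are therefore independent when $|x-x'|>5\sqrt t$. So $Q$ has conditional mean $\int_Oq_xdx$ and conditional variance at most $Ct^{d/2}$. Chebyshev's inequality completes the proof. $\Box$

Consider the countable family of triples $(\delta,O,e)$ in which $\delta$ is rational, $O$ has a rational center and radius, and $e$ belongs to a countable dense subset of the sphere.

Let $\theta_0\in H^1$ be non-constant. A Sobolev function agrees with a $C^1$ function, together with its gradient, outside a set of arbitrarily small measure [10]. Hence there are $g\in C^1$ and a set $E$ of positive measure on which $\theta_0=g$ and $\nabla g\ne0$. Almost surely, $u(0,\cdot)\ne0$ almost everywhere. We may thus choose a density point $x_0$ of $E$ with $u(0,x_0)\ne0$ and $a=|\nabla g(x_0)|>0$.

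Choose a triple from our family, first $\delta$, then $e$, and then a small $O\ni x_0$, so that
$$4\delta\le|u(0,\cdot)|\le1/(4\delta)\ \text{ on }O,\qquad|2O\setminus E|\le c|O|/16,\qquad|\nabla g-ae|\le ac^2/2\ \text{ on }2O.$$
Suppose that $\sqrt t$ is smaller than the radius of $O$ and that $\mathcal B(t,\kappa)$ does not occur. For $x\in O$, on $A_x$ both endpoints lie in $2O$, and
$$|g(X^x_t)-g(X'^x_t)|\ge acr/2 .$$
Each particle preserves Lebesgue measure. The part of $Q$ on which one of the endpoints lies outside $E$ is therefore at most $2|2O\setminus E|\le c|O|/8$. By (5.1),
$$\mathcal E_\kappa(t,\theta_0)\ge\frac{c|O|}{16}\Big(\frac{acr}2\Big)^2.\tag{5.2}$$
This lower bound does not depend on $\kappa$.

To prove (i), fix a triple. By Lemma 5.1, we can choose $t_j\to0$ such that $\mathbb P[\mathcal B(t_j,\kappa)]\le2^{-j}$ for all small $\kappa$. By Fatou's lemma, the probability that $\mathcal B(t_j,\kappa_n)$ occurs for all large $n$ is at most $2^{-j}$. By the Borel–Cantelli lemma, almost surely, for all large $j$ the event $\mathcal B(t_j,\kappa_n)$ fails for infinitely many $n$. This holds for all triples at once, on an event that does not involve $\theta_0$. Now (5.2), with $t=t_j\le T$, proves (i).

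To prove (ii), fix $\theta_0$ and $\eta>0$. With probability at least $1-\eta$, a suitable triple with $a\ge1/N$ can be found among the first $N$ triples, provided $N$ is large. Choose $t\le T$ so small that the union of the corresponding $N$ events $\mathcal B(t,\kappa)$ has probability at most $\eta$ for all $\kappa\le t^{4/p}$. Then (5.2) gives a deterministic positive lower bound on $\mathcal E_\kappa(T,\theta_0)$ with probability at least $1-2\eta$. $\Box$

## Appendix A. The proof of Lemma 3.6

In this appendix $a\prec a'$ means $a\le Cr^{-C'\beta}a'$ with $C'$ independent of $\beta$. Since $\gamma\le\beta$, this absorbs powers of $\Lambda$. On $\Omega_t$ we have $\|\nabla^jv\|_\infty\prec r^{\alpha-j}$ for $j\le2$.

Let $H=\Lambda r^{1-\beta}$ and $s_0=s-H$. In $\mathcal I(v)-\mathcal J$ we discard the times $s<H$ and replace $1_{\tau>s}$ by $1_{\tau>s_0}$. Both changes affect a set of times of length at most $H$, and they cost $\prec r^\alpha$. We then work on $\Omega_t\cap\{\tau>s_0\}$.

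**The expansion.** Put $W=u(X_{s_0})$. For $\sigma\in[s_0,s]$ define
$$Y_\sigma=X_{s_0}+(\sigma-s_0)W+\sqrt{2\kappa}\,(B_\sigma-B_{s_0}).$$
Define $Y'_\sigma$ in the same way from $X'_{s_0}$ and $B'$, with the same $W$. Both particles remain within $CH$ of $X_{s_0}$. The Hölder bound on $u$ and the inequality $\kappa\le r^\xi$ give
$$|X_\sigma-Y_\sigma|+|X'_\sigma-Y'_\sigma|+|D_\sigma-D_{s_0}|\prec r^{1+\alpha}.\tag{A.1}$$

Let $u^\flat$ be the sum of the fields $u_\rho$ with $\rho\ge r^{1+\alpha/2}$. Set
$$J=\int_{s_0}^s\big(u^\flat(Y_\sigma)-W\big)d\sigma,$$
and define $J'$ likewise. We have
$$X_s-Y_s-J=\int_{s_0}^s\big(u^\flat(X_\sigma)-u^\flat(Y_\sigma)\big)d\sigma+\int_{s_0}^s(u-u^\flat)(X_\sigma)d\sigma .$$
By (A.1) and the Lipschitz bound on $u^\flat$, the first integral is $\prec r^{1+3\alpha/2}$. By the supremum bound on $u-u^\flat$, the second is $\prec r^{1+\alpha+\alpha^2/2}$. The same estimates hold for $X'$.

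Let $\tilde D=Y_s-Y_s'$. Taylor's formula shows that, up to an error $\prec r^{-p+\alpha^2/2}$, the integrand $\nabla f(s,D_s)\cdot(v(X_s)-v(X'_s))$ equals $T_1+T_2+T_3$, where
$$T_1=\nabla f(s,\tilde D)\cdot\big(v(Y_s)-v(Y_s')\big),$$
$$T_2=\nabla f(s,\tilde D)\cdot\big((J\cdot\nabla)v(Y_s)-(J'\cdot\nabla)v(Y'_s)\big),$$
$$T_3=\nabla^2f(s,\tilde D):(J-J')\otimes\big(v(Y_s)-v(Y'_s)\big).$$

**The conditional means.** Apply Lemma 3.2 with $K=X[0,s_0]\cup X'[0,s_0]$ and with $\rho$ the largest scale in $v$. The paths $Y,Y'$ and the event $\{\tau>s_0\}$ are $\mathcal F(K)$-measurable. So is $J-\int_{s_0}^sv(Y_\sigma)d\sigma$, and so is its analogue for $J'$.

Consider the $\mathcal F(K)$-measurable event that $Y_s$ and $Y_s'$ are at distance at least $\rho$ from $\hat K$. By (3.2) and (A.1), it contains $\Omega_t\cap\{\tau>s_0\}$. At a cost $O(r^N)$ we replace the indicator of $\Omega_t$ by the indicator of this event, and then condition on $\mathcal F(K)$.

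The conditional mean of $T_1$ is zero. That of $T_2$ is also zero, since $\sum_j\partial_j(C_v)_{ij}=0$. The conditional mean of $T_3$ is
$$\nabla^2f(s,\tilde D):\int_{s_0}^s\Theta(s-\sigma)\big[C_v(Y_s-Y_\sigma)+C_v(Y'_s-Y'_\sigma)-C_v(Y_s-Y'_\sigma)-C_v(Y'_s-Y_\sigma)\big]d\sigma .\tag{A.2}$$

**The identification of the generator.** We return to $\Omega_t$. By (3.1) and (A.1), up to errors $\prec r^{1+p\alpha}$, the four arguments of $C_v$ in (A.2) are
$$(s-\sigma)U,\qquad(s-\sigma)U,\qquad(s-\sigma)U+D_s,\qquad(s-\sigma)U-D_s .$$
We also have $|\nabla C_v|\prec r^{2\alpha-1}$, $|\Theta(s-\sigma)-1|\le CH$ and $|\tilde D-D_s|\prec r^{1+\alpha}$.

Since $H|U|$ exceeds $\rho+|D_s|$, the integral in $s-\sigma$ can be extended to $[0,\infty)$. As $C_v$ is even, (A.2) equals
$$\nabla^2f(s,D_s):\sum_{r^{1+\beta}\le\rho'\le r^{1-\beta}}\mathcal A_{\rho'}(D_s,U),$$
up to an error $\prec r^{-p+p\alpha}$. By (2.2), the scales missing from this sum have total size at most
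$$C\big(r^{\xi(1+\beta)}+R^2r^{-p(1-\beta)}\big)\preceq r^{\xi+p\beta}.$$
They change the integrand by $\preceq r^{-p+p\beta}$.

Integrating over a time at most $r^p$, we obtain
$$|\mathcal I(v)-\mathcal J|\preceq r^{\min(\alpha^2/2,\;p\alpha)-C'\beta}+r^{p\beta}.$$
For sufficiently small $\beta$ the second term dominates. $\Box$
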